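\documentclass[letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\left\langle #1\mid #2\right\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Fourier Frames on Fractals with Pisot and Salem Scaling\thanks{AMS
Subject Classification: 42C15, 28A80, 42A55, 11R06. Keywords: Hausdorff measure,
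Cantor set, Fourier frame, Riesz product, Pisot number, Salem number, algebraic
unit.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\mu_{\theta,N}$ be the normalized Hausdorff measure on the Cantor set with
scaling number $\theta>N$ and digits $0,\dots,N-1$. The middle-third measure
$\mu_{3,2}$ was recently shown to have no Fourier frame. We show that for
algebraic units $\theta$ the existence of a Fourier frame depends on the Galois
conjugates of $\theta$. If a power of $\theta$ is a quadratic unit, there is
none, and this remains true for every separated set of integer digits. Every
Pisot unit excludes Fourier frames above an explicit dimension less than $1$. In
contrast, $\mu_{\theta,N}$ has a Fourier frame for every Salem number
$\theta\ge 4N-2$, and for almost all units of each degree $d\ge3$.

The two results lead to a dichotomy for every real $\theta>1$ no power of which
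is a rational integer or a complex cubic unit: either a power of $\theta$ is a
quadratic unit, or $\mu_{\theta^k,N}$ has a Fourier frame for all large $k$.
\end{abstract}

\tableofcontents

\section{Introduction}

We take up three connected problems about Cantor sets with an irrational scaling
number: (1) an arithmetic obstruction to Fourier frames, which appears for Pisot
units; (2) a construction of Fourier frames from Riesz products, which works for
Salem numbers and most other units; and (3) a dichotomy that says which of the
two prevails.

Fix $\theta>1$ and a set $\D\subset\Z$ of $N\ge2$ digits. Throughout, we assume
that the map
\begin{equation}\label{eq:coding}
\D^{\N}\ni(a_j)\longmapsto\sum_{j\ge1}a_j\theta^{-j}
\end{equation}
is injective. Its image is a Cantor set $\C$ of dimension $s=\log N/\log\theta$.
The normalized Hausdorff measure $\mu=\mu_{\theta,\D}$ on $\C$ makes the digits
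independent and uniformly distributed \cite{Hut81}. For $\D=\{0,\dots,N-1\}$ and
$\theta>N$ we write $\mu_{\theta,N}$. With $e(t)=e^{2\pi it}$ and
$e_\lambda(x)=e(\lambda x)$, a \emph{Fourier frame} is a frame for $L^2(\mu)$ of
the form $\{e_\lambda\mid\lambda\in\Lambda\}$, $\Lambda\subset\R$.

Jorgensen and Pedersen \cite{JoPe98} found that $\mu_{4,2}$ has an orthonormal
basis of exponentials and that $\mu_{3,2}$ does not. Dutkay and Jorgensen
\cite{DuJo06} showed that wavelet bases survive where this Fourier duality
fails. Their Hilbert space is built from translates of $\C$, and a Riesz product
governs its spectral theory. The duality itself is rare: by \cite{Dai12,DHL14},
$\mu_{\theta,N}$ has an orthonormal basis of exponentials only when
$\theta\in N\Z$. So the main question became the one Strichartz \cite{Str00}
asked for $\mu_{3,2}$: is there at least a Fourier frame?

De Dios Pont, Liehr and Taylor \cite{DLT26} recently answered it negatively for
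$N=2$ and odd integers $\theta$. Fu, Song and Wang \cite{FSW26} treated the
scaling numbers with an odd integer power, and Fu and Wang \cite{FuWa26} extended
the obstruction to consecutive digits. Necessary conditions involving weights and
overlaps are in \cite{DuLa14,Wang26,WaTa26}; they hold for all our measures. Lai
and Wang \cite{LaWa17} constructed non-spectral fractal measures with Fourier
frames, using scaling numbers that change from level to level. As far as we know,
the question has not been decided for any algebraic unit $\theta>N$.

A \emph{unit} is an algebraic integer whose reciprocal is also one. A real
algebraic integer $\theta>1$ is a \emph{Pisot number} if its other conjugates lie
in the open unit disc. It is a \emph{Salem number} if they lie in the closed disc
and at least one lies on the circle; then $1/\theta$ is among them. A cubic unit
is \emph{complex} if it has non-real conjugates. Units are a rigid case of the
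problem. The function $e_\lambda$ is determined by the phases
$\lambda\theta^{-j}$ mod $1$, and for a unit of degree $d$, any $d$ consecutive
phases determine all the others, in both directions.

Regarding (1), we prove in Theorem \ref{thm:pisot} that $\mu_{\theta,\D}$ has no
Fourier frame if some power of $\theta$ is a quadratic unit, whatever the digits
are. Thus $\theta=1+\sqrt2$, $\frac{3+\sqrt5}2$, $2+\sqrt3,\dots$ all behave like
$\theta=3$, although no power of them is rational. For any Pisot unit the same
conclusion holds once
\[
s>\frac{\log\theta}{\log(\theta/\varrho)},
\]
where $\varrho<1$ is the largest modulus of the other conjugates. The cause is
that digit expansions collide modulo $1$ exponentially often.

Regarding (2), Theorem \ref{thm:frame} gives a Fourier frame for $\mu_{\theta,N}$
unless $\theta$ is a root of a nonzero integer polynomial in which all
coefficients but one have modulus at most $2N-2$. This covers every Salem number
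$\theta\ge4N-2$, almost all units of each degree $d\ge3$, and every
transcendental $\theta>N$. None of these measures has an orthonormal basis of
exponentials. The proof compresses translations to $L^2(\mu)$ and combines them
with coefficients taken from finite Riesz products.

Regarding (3), Theorem \ref{thm:dichotomy} shows that quadratic units are the
only obstruction that persists for high powers of $\theta$, if we set aside roots
of rational integers and of complex cubic units. We do not obtain a
classification of all pairs $(\theta,N)$; Remark \ref{rem:open} says what is
left.

Section \ref{sec:measure} collects facts about $\mu$. Sections \ref{sec:pisot}
and \ref{sec:riesz}, which are independent of each other, contain the obstruction
and the construction. Section \ref{sec:conj} contains the number theory, and
Section \ref{sec:ex} gives examples. We work with the following notion from
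\cite{DHW14}. Put
$\hat f(\lambda)=\ip{e_\lambda}{f}=\int f\,\overline{e_\lambda}\,d\mu$.

\begin{definition}
A positive Borel measure $\Gamma$ on $\R$ is a \emph{frame measure} for $\mu$,
with bounds $0<A\le B<\infty$, if
\[
A\|f\|^2\le\int_\R|\hat f(\lambda)|^2\,d\Gamma(\lambda)\le B\|f\|^2,
\qquad f\in L^2(\mu).
\]
\end{definition}

Fourier frames are the case where $\Gamma$ is a counting measure.

\section{The Hausdorff Measure and its Translates}\label{sec:measure}

We identify a point of $\C$ with its digits, and set $H=L^2(\mu)$ and
$m(t)=\frac1N\sum_{a\in\D}e(at)$. For a finite set $I\subset\N$, let
$H_I\subset H$ be the space of functions of the digits $a_j$, $j\in I$. It has
dimension $N^{|I|}$. Put
\[
e_\lambda^I=\prod_{j\in I}e(\lambda a_j\theta^{-j})\in H_I,\qquad
\Phi_I(\lambda)=\prod_{j\notin I}|m(\lambda\theta^{-j})|^2 .
\]

\begin{proposition}\label{prop:block}
\textup{(i)} For $f\in H_I$ we have
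$|\hat f(\lambda)|^2=\Phi_I(\lambda)\,|\ip{e^I_\lambda}{f}|^2$.

\noindent\textup{(ii)} For every orthonormal basis $(f_u)$ of $H_I$ we have
$\sum_u|\hat f_u|^2=\Phi_I$.

\noindent\textup{(iii)} If $\Gamma$ is a frame measure with bounds $A,B$, then
$AN^{|I|}\le\int\Phi_I\,d\Gamma\le BN^{|I|}$.
\end{proposition}

\begin{proof}
For (i), integrate out the digits outside $I$. Since $\|e_\lambda^I\|=1$, (ii)
follows. Applying the frame inequalities to each $f_u$ gives (iii).
\end{proof}

In the rest of this section $\D=\{0,\dots,N-1\}$ and $\theta>N$. The convex hull
of $\C$ is $[0,\Delta]$, where $\Delta=(N-1)/(\theta-1)<1$. Put $g=1-\Delta$. A
\emph{cylinder of level $n$} is a subset of $\C$ obtained by fixing
$a_1,\dots,a_n$; it is a translate of $\theta^{-n}\C$. The gaps created at step
$n$ of the construction of $\C$ have length $g\theta^{-n}$. So every gap has
length at most $g/\theta$, and the convex hulls of distinct cylinders of level
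$n$ are at distance at least $g\theta^{-n}$.

Since Hausdorff measure is translation invariant, each $\gamma\in\R$ defines a
partial isometry of $H$ by
\[
(T_\gamma f)(x)=
\begin{cases}f(x-\gamma)&\text{if }x\in\C\cap(\C+\gamma),\\
0&\text{otherwise.}\end{cases}
\]
The next lemma says that only exact coincidences of cylinders contribute to
$T_\gamma$. More general results of this kind are in \cite{EKM10}.

\begin{lemma}\label{lem:overlap}
Let $U_n$ be the union of the cylinders of level $n$ that have the form
$Z+\gamma$, with $Z$ a cylinder of level $n$. Then the sets $U_n$ increase, and
their union is $\C\cap(\C+\gamma)$ up to a $\mu$-null set. Hence, for almost
every $x\in\C\cap(\C+\gamma)$, the digits of $x$ and $x-\gamma$ agree from some
place on.
\end{lemma}

\begin{proof}
It is clear that $U_n\subset U_{n+1}\subset\C\cap(\C+\gamma)$. We find $c>0$ such
that
\begin{equation}\label{eq:porous}
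\mu(Z\setminus(\C+\gamma))\ge c\,\mu(Z)
\end{equation}
for every $n$ and every cylinder $Z\not\subset U_n$ of level $n$. This suffices.
Indeed, by martingale convergence, for almost every $x\in\C\cap(\C+\gamma)$ the
inequality \eqref{eq:porous} fails for all small cylinders containing $x$.

Rescale $Z$ to $\C$. Then $\C+\gamma$ becomes a union of translates $\C+t$, with
$t\ne0$, whose convex hulls are at mutual distance at least $g$. If $\C$ meets
none of them, there is nothing to prove.

Suppose $\C$ meets two of them. Then $[0,\Delta]$ contains an open interval of
length $g$ that misses all the translates. Its middle half is longer than any gap
of $\C$, so it contains a point of $\C$. The interval therefore has measure at
least $\inf_{x\in\C}\mu((x-g/4,x+g/4))>0$.

Suppose $\C$ meets only $\C+t$. By the symmetry $x\mapsto\Delta-x$ we may take
$t>0$. Let $p\ge0$ be the largest integer with $t<g\theta^{-p}$, and let $p=0$ if
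$t\ge g$. Let $x$ lie in a cylinder of level $p$, at distance less than
$g\theta^{-p-1}$ from its left endpoint. As $g\theta^{-p-1}\le t$, the point
$x-t$ is negative or lies in the gap to the left of that cylinder. So
$x\notin\C+t$. These points $x$ have total measure $\mu([0,g/\theta))>0$.
\end{proof}

\section{Pisot Units}\label{sec:pisot}

Consider first $\theta=\frac{3+\sqrt5}2$. Here $\theta^j+\theta^{-j}\in\Z$. So
once the phase $\lambda\theta^{-i}$ is fixed modulo $1$, each phase to the left
of $i$ determines its mirror image to the right, and the available functions
$e_\lambda$ span only a small subspace. But a frame measure is forced to fix one
phase at a zero of $m$. We now turn this conflict into an inequality. The digit
set $\D$ is arbitrary in this section.

\begin{theorem}\label{thm:collide}
Let $r\in\N$, and suppose that $\beta=\theta^r$ is algebraic and has a conjugate
$\beta'$ with $|\beta'|<1$. Let $b(L,L')$ be the number of residues modulo $1$ of
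the sums
\[
\sum_{j=-L'}^{L}d_j\beta^j,\qquad d_j\in\D .
\]
There is a constant $C_0=C_0(\theta,r,\D)$ such that the bounds of every frame
measure for $\mu_{\theta,\D}$ satisfy
\begin{equation}\label{eq:collide}
\frac AB\le C_0\,(L+L')\,\frac{b(L,L')}{N^{L+L'}},\qquad L,L'\ge1 .
\end{equation}
\end{theorem}

\begin{proof}
Fix $L,L'$. Put $b=b(L,L')$ and $\ell=r(L+L')$. For $n\ge rL$ let
$W=W_n=\{n+1,\dots,n+\ell\}$. The function $m$ has at most $h=\max\D-\min\D$
zeros $\zeta$ in $[0,1)$. Fix $\delta>0$, and for $i\in W$ put
\[
\Omega_{i,\zeta}=\{\lambda\in\R\mid\dist(\lambda\theta^{-i}-\zeta,\Z)\le\delta\}.
\]
Let $G_n$ be the complement of the union of these sets, of which there are at
most $\ell h$.

\smallskip\noindent\emph{Step 1: the mass on $G_n$.} This use of dominated
convergence is adapted from \cite{DLT26}. We have
\[
\Phi_\emptyset(\lambda)=\Phi_{W_n}(\lambda)
\prod_{i\in W_n}|m(\lambda\theta^{-i})|^2 .
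\]
On $G_n$ the product is bounded below by a positive constant independent of $n$.
For fixed $\lambda$ it tends to $1$ as $n\to\infty$. Since
$\int\Phi_\emptyset\,d\Gamma\le B$, Fatou's lemma for dominated sequences gives
\begin{equation}\label{eq:good}
\limsup_{n\to\infty}\int_{G_n}\Phi_{W_n}\,d\Gamma\le B .
\end{equation}

\noindent\emph{Step 2: the mass on $\Omega_{i,\zeta}$.} Fix $n$, $i$ and $\zeta$.
Put
\[
J=\{i-rj\mid -L'\le j\le L\},\qquad I=W\cup J,\qquad
y=\sum_{j=-L'}^La_{i-rj}\,\beta^j .
\]
Then $e_\lambda^J=e(\lambda\theta^{-i}y)$ and $|I|\le2\ell+1$. Let $\E$ be the
conditional expectation given $y$ mod $1$ and all the digits outside $J$. Define
an orthogonal projection by
\[
Qf=e(\zeta y)\,\E\bigl(e(-\zeta y)f\bigr).
\]
It leaves $H_I$ invariant. For each $k\in\Z$ it fixes the function
$e((\zeta+k)y)\,e_\lambda^{I\setminus J}$. Hence
\[
\|e_\lambda^I-Qe_\lambda^I\|\le\eta:=2\pi\delta\max|y|,
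\qquad\lambda\in\Omega_{i,\zeta},
\]
and $\eta$ does not depend on $n$, $i$ or $\zeta$. For a unit vector $f\in H_I$,
Proposition \ref{prop:block}(i), applied to $f-Qf$, gives
$|\hat f|\le|\widehat{Qf}|+\eta\,\Phi_I^{1/2}$ on $\Omega_{i,\zeta}$. Therefore
\[
\int_{\Omega_{i,\zeta}}|\hat f|^2\,d\Gamma\le2B\|Qf\|^2+2B\eta^2N^{2\ell+1}.
\]
For $u\in\D^W$, let $\chi_u$ be the indicator function of the set where the
digits in $W$ equal $u$. The functions $N^{\ell/2}\chi_u$ form an orthonormal
basis of $H_W$, and $|Q\chi_u|\le\E\chi_u$ pointwise. Summing over $u$ gives
\begin{equation}\label{eq:bad}
N^{-\ell}\int_{\Omega_{i,\zeta}}\Phi_W\,d\Gamma
\le2B\sum_u\|\E\chi_u\|^2+2B\eta^2N^{2\ell+1}.
\end{equation}

\noindent\emph{Step 3: counting.} Divide $\D^J$ into classes according to $y$ mod
$1$. There are $b$ classes. Write $[a]$ for the class of $a$. Since
$\|\E\chi_u\|^2=\int\chi_u\,\E\chi_u\,d\mu$,
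\begin{equation}\label{eq:class}
\sum_u\|\E\chi_u\|^2=N^{-|J|}\sum_{a\in\D^J}
\frac{\#\{a'\in[a]\mid a'=a\text{ on }W\cap J\}}{\#[a]} .
\end{equation}
By the choice of $\ell$, the set $W$ contains either all the places $i-rj$ with
$0\le j\le L$, or all those with $-L'\le j\le0$. Let $a'$ be counted in the
numerator, and consider the integer $w=y(a)-y(a')$.

In the first case $w$ is a combination of negative powers of $\beta$ with integer
coefficients of modulus at most $h$. So $|w|\le h/(\beta-1)$. In the second case
it is such a combination of positive powers. We may then replace $\beta$ by
$\beta'$, and get $|w|\le h/(1-|\beta'|)$.

The map $y$ is injective on $\D^J$, because \eqref{eq:coding} is injective. So
the numerator in \eqref{eq:class} is at most a constant
$\kappa=\kappa(\beta,\D)$. Since $\sum_a1/\#[a]=b$, the sum \eqref{eq:class} is
at most $\kappa bN^{-(L+L')}$.

\smallskip
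Finally, $AN^\ell\le\int\Phi_W\,d\Gamma$ by Proposition \ref{prop:block}(iii).
Split this integral into the parts over $G_n$ and over the sets
$\Omega_{i,\zeta}$. Use \eqref{eq:good} and \eqref{eq:bad}, let $n\to\infty$, and
then let $\delta\to0$. The result is
\[
A\le BN^{-\ell}+2B\,\ell h\,\kappa\,bN^{-(L+L')},
\]
which implies \eqref{eq:collide}.
\end{proof}

\begin{theorem}\label{thm:pisot}
In each of the following cases $\mu_{\theta,\D}$ has no frame measure, and in
particular no Fourier frame.

\noindent\textup{(i)} Some power of $\theta$ is a quadratic unit.

\noindent\textup{(ii)} $\theta$ is a Pisot unit and
$s>\log\theta/\log(\theta/\varrho)$, where $\varrho$ is the largest modulus of
the other conjugates of $\theta$.
\end{theorem}

\begin{proof}
(i) Let $\beta=\theta^r$ be a quadratic unit. Its conjugate is
$\beta'=\epsilon/\beta$ with $\epsilon=\pm1$, and
$\beta^j+\epsilon^j\beta^{-j}\in\Z$. Hence
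\[
\sum_{j=-L}^Ld_j\beta^j\equiv\sum_{j=1}^L(d_{-j}-\epsilon^jd_j)\beta^{-j}
\pmod 1 .
\]
Neither the sum nor the difference is injective on $\D\times\D$. So
$b(L,L)\le(N^2-1)^L$, and the right side of \eqref{eq:collide} tends to $0$.

(ii) Take $r=1$. Put $\alpha=\log(1/\varrho)/\log\theta$ and
$L=\lfloor\alpha L'\rfloor$, so that $\theta^L\le\varrho^{-L'}$. The hypothesis
says that $N^{1+\alpha}>\theta$. Below, $C$ denotes constants that depend only on
$\theta$ and $\D$.

Let $y=\sum_{j=-L'}^Ld_j\theta^j$ and $\xi=y-\lfloor y\rfloor$. As $\theta$ is a
unit, $\xi$ is an algebraic integer of $\mathbb{Q}(\theta)$. It lies in $[0,1)$.
For every other embedding $\sigma$ of this field,
\[
|\sigma\xi|\le|\sigma y|+|\lfloor y\rfloor|
\le C|\sigma\theta|^{-L'}+C\theta^L\le C|\sigma\theta|^{-L'} .
\]
The algebraic integers form a lattice under the Minkowski embedding. The region
just described is covered by at most
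$C\prod_\sigma|\sigma\theta|^{-L'}=C\theta^{L'}$ unit cubes. So
$b(L,L')\le C\theta^{L'}$. The right side of \eqref{eq:collide} is then at most
$CL'(\theta/N^{1+\alpha})^{L'}$, which tends to $0$.
\end{proof}

\section{Riesz Products and Frame Measures}\label{sec:riesz}

From now on $\D=\{0,\dots,N-1\}$, $\theta>N$ and $K=2N-2$.

\begin{definition}
A \emph{relation} for $\theta$ is an identity
\begin{equation}\label{eq:relation}
w=\sum_{j\ne0}c_j\theta^j,\qquad w,c_j\in\Z,\quad|c_j|\le K,
\end{equation}
in which the sum is finite and some $c_j$ is nonzero. We call $\theta$
\emph{$N$-free} if it has no relation.
\end{definition}

Equivalently, $\theta$ is not a root of a nonzero integer polynomial all of whose
coefficients, with at most one exception, have modulus at most $K$.

For a finite positive Borel measure $\Gamma$ on $\R$, put
$S_\Gamma f=\int\hat f(\lambda)e_\lambda\,d\Gamma(\lambda)$. This is a positive
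trace class operator on $H$, and $\ip{f}{S_\Gamma f}=\int|\hat f|^2d\Gamma$. The
operators $S_\Gamma$ form a convex cone $\mathcal{S}$. Let $\W$ be its closure in
the weak$^*$ topology of $B(H)$, the dual of the trace class. Then $\W$ is a
convex cone of positive operators, and it is closed in norm. We first exhibit
elements of $\W$, and then return from $\W$ to $\mathcal{S}$.

\begin{lemma}\label{lem:toeplitz}
Let $G(\lambda)=\sum_\gamma G_\gamma\,e(-\gamma\lambda)$ be a finite sum with
real frequencies $\gamma$. If $G\ge0$ on $\R$, then
$\sum_\gamma G_\gamma T_\gamma\in\W$.
\end{lemma}

\begin{proof}
Let $F(t)=\max(0,1-|t|/g)$. Then $F(t)=\int e(\lambda t)\varphi(\lambda)\,d\lambda$
with an integrable $\varphi\ge0$, the Fej\'er kernel. Put
\[
d\Gamma_n(\lambda)=N^n\theta^{-n}\,G(\lambda)\,\varphi(\theta^{-n}\lambda)\,d\lambda .
\]
Then $S_{\Gamma_n}=\sum_\gamma G_\gamma A_{n,\gamma}$, where
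\[
(A_{n,\gamma}f)(x)=N^n\int F\bigl(\theta^n(x-\gamma-y)\bigr)f(y)\,d\mu(y).
\]
An open interval of length $2g\theta^{-n}$ meets at most two cylinders of level
$n$. So the integrals of the kernel in either variable are at most $2$, and
$\|A_{n,\gamma}\|\le2$ by Schur's test. It suffices to prove that
$A_{n,\gamma}\to c_*T_\gamma$ weakly, where
$c_*=\iint F(x-y)\,d\mu(x)\,d\mu(y)>0$.

Let $Z,Z'$ be cylinders, and let $n$ exceed their levels. We compute
$\int_ZA_{n,\gamma}\chi_{Z'}\,d\mu$. Suppose $x$ lies in a cylinder
$Z_0+\gamma\subset U_n$ of level $n$. The kernel then vanishes unless $y\in Z_0$.
Its integral over $(Z_0+\gamma)\times Z_0$ is $c_*N^{-n}$, by scaling. So the
points of $U_n$ contribute
\[
c_*\,\mu\bigl(U_n\cap Z\cap(Z'+\gamma)\bigr),
\]
which tends to $c_*\ip{\chi_Z}{T_\gamma\chi_{Z'}}$ by Lemma \ref{lem:overlap}.
The other points contribute at most
\[
2\,\mu\{x\in\C\setminus U_n\mid\dist(x,\C+\gamma)\le g\theta^{-n}\}.
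\]
These sets decrease to $(\C\cap(\C+\gamma))\setminus\bigcup_nU_n$, which is null
by the same lemma.
\end{proof}

Let $P_j$ be the identity $\one$ minus the operator that averages over the digit
$a_j$. The $P_j$ are commuting orthogonal projections.

\begin{proposition}\label{prop:riesz}
If $\theta$ is $N$-free, then for every finite $W\subset\N$,
\[
Y_W:=\one-\prod_{j\in W}\Bigl(\one-\tfrac13P_j\Bigr)\in\W .
\]
\end{proposition}

\begin{proof}
Let $\sigma_{j,k}$ be the operator that acts on the digit $a_j$ alone by the
$N\times N$ matrix with entry $1$ at $(a,a')$ if $a-a'=k$, and $0$ otherwise. It
is zero for $|k|\ge N$.

Fix $i\in W$. Let $\gamma=\sum_{j\in W}k_j\theta^{-j}$, where $k_i\in\Z$ is
arbitrary and $|k_j|\le N-1$ for $j\ne i$. Put $k_j=0$ for $j\notin W$. By Lemma
\ref{lem:overlap}, for almost every $x\in\C\cap(\C+\gamma)$ the digits $a_j$ of
$x$ and $a'_j$ of $x-\gamma$ agree eventually. So
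\[
\sum_j(k_j-a_j+a'_j)\,\theta^{-j}=0
\]
is a finite sum, and its coefficients with $j\ne i$ have modulus at most $K$. As
$\theta$ is $N$-free, $a_j-a'_j=k_j$ for all $j$. Conversely, if $a_j-k_j\in\D$
for all $j$, then $x-\gamma\in\C$. Hence
\begin{equation}\label{eq:factor}
T_\gamma=\prod_{j\in W}\sigma_{j,k_j}.
\end{equation}

Let $p(t)=\sum p_ke(-kt)$ and $q(t)=\sum q_ke(-kt)$ be nonnegative trigonometric
polynomials, with $q$ of degree at most $N-1$. Apply Lemma \ref{lem:toeplitz} to
the Riesz product
\[
G(\lambda)=p(\lambda\theta^{-i})\prod_{j\in W\setminus\{i\}}q(\lambda\theta^{-j}).
\]
By \eqref{eq:factor},
\begin{equation}\label{eq:tensor}
\Bigl(\sum_kp_k\sigma_{i,k}\Bigr)\prod_{j\in W\setminus\{i\}}
\Bigl(\sum_kq_k\sigma_{j,k}\Bigr)\in\W .
\end{equation}

We now choose $p$ and $q$, noting that $\sum_k\sigma_{j,k}=N(\one-P_j)$. Let $p$
run through the Fej\'er means of the measure $\sum_{a=1}^{N-1}\delta_{a/N}$,
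which is carried by the zeros of $m$. Then $p_0\to N-1$, and $p_k\to-1$ for
$0<|k|<N$. So the first factor in \eqref{eq:tensor} tends in norm to $NP_i$. For
$q$ take
\[
q(t)=1+u\sum_{0<|k|<N}e(-kt),\qquad0\le u\le1/K .
\]
This is nonnegative, and
\[
\sum_kq_k\sigma_{j,k}=(1-u+uN)(\one-vP_j),\qquad v=\frac{uN}{1-u+uN}.
\]
As $u$ varies, $v$ covers $[0,N/(3N-3)]\supset[0,1/3]$. Thus
$P_i\prod_{j\in W\setminus\{i\}}(\one-vP_j)\in\W$ for every $i\in W$ and
$0\le v\le1/3$. The sum of these operators over $i$ is
$-\frac{d}{dv}\prod_{j\in W}(\one-vP_j)$. Its integral over $[0,1/3]$ is $Y_W$.
\end{proof}

Let $E_n$ be the projection onto $H_{\{1,\dots,n\}}$. In particular
$E_0=S_{\delta_0}$ is the projection onto the constants. The next lemma uses the
convexity argument familiar from quasicentral approximate units \cite{Arv77}.

\begin{lemma}\label{lem:truncate}
Let $Y\in\W$, $n_*\in\N$ and $\varepsilon>0$. There are $S\in\mathcal{S}$ and a
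finite convex combination $Y'$ of the operators $E_nYE_n$, $n\ge n_*$, such that
$\|S-Y'\|<\varepsilon$.
\end{lemma}

\begin{proof}
Otherwise $\mathcal{S}$ and the convex hull of these operators are at positive
distance in the real Banach space of self-adjoint compact operators. By the
Hahn--Banach theorem there is a self-adjoint trace class operator $\Theta$ with
\[
\sup_{S\in\mathcal{S}}\tr(\Theta S)<\inf_{n\ge n_*}\tr(\Theta E_nYE_n).
\]
Since $\mathcal{S}$ is a cone, the left side is $0$. Hence $\tr(\Theta Y)\le0$,
because $Y\in\W$. But $\tr(\Theta E_nYE_n)\to\tr(\Theta Y)$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:frame}
If $\theta>N$ is $N$-free, then $\mu_{\theta,N}$ has a frame measure with bounds
$1/4$ and $3$, and it has a Fourier frame.
\end{theorem}

\begin{proof}
The space $H$ is the orthogonal sum of the joint eigenspaces of the $P_j$. These
are indexed by the finite sets $I\subset\N$: on the space with index $I$,
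$P_j=1$ if $j\in I$ and $P_j=0$ otherwise. There $Y_W$ acts as
$1-(2/3)^{|I\cap W|}$. The projection $E_n$ acts as $1$ if
$I\subset\{1,\dots,n\}$, and as $0$ otherwise.

We choose integers $0=n_0<n_1=1<n_2<\cdots$ and finite measures $\Gamma_k$ by
induction. Given $n_k$ and $n_{k+1}$, let $W=\{n_k+1,\dots,n_{k+1}\}$. The
eigenvalues above show that $Y_W$ commutes with every $E_n$, and that
\[
\tfrac13(E_{n_{k+1}}-E_{n_k})\le Y_W\le\one-E_{n_k}.
\]
By Proposition \ref{prop:riesz} and Lemma \ref{lem:truncate}, there are
$\Gamma_k$ and a convex combination $Y'_k$ of operators $E_nY_W$, $n\ge n_{k+1}$,
with
\[
\|S_{\Gamma_k}-Y_k'\|<2^{-k}/24 .
\]
Choose $n_{k+2}$ larger than every $n$ that occurs in $Y'_k$. Then
\[
\tfrac13(E_{n_{k+1}}-E_{n_k})\le Y'_k\le E_{n_{k+2}}-E_{n_k}.
\]
Summing over $k\ge0$ gives $\frac13\one\le E_0+\sum_kY'_k\le2\cdot\one$. The
errors add up to less than $1/12$. So $\Gamma=\delta_0+\sum_k\Gamma_k$ is a
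$\sigma$-finite frame measure with bounds $1/4$ and $3$.

We now use the theorem of Freeman and Speegle \cite{FrSp19}: if a measurable
family $(x_t)$ is a continuous frame for a separable Hilbert space with respect
to a $\sigma$-finite measure, and $\sup_t\|x_t\|<\infty$, then some sequence
$(x_{t_j})$ is a frame. Since $\|e_\lambda\|=1$, we get a frame
$(e_{\lambda_j})$. The number of times a frequency occurs in it is at most the
upper frame bound. Deleting repetitions therefore leaves a Fourier frame.
\end{proof}

\section{Conjugates and the Dichotomy}\label{sec:conj}

A relation \eqref{eq:relation} remains true when $\theta$ is replaced by a
conjugate. We will use the following estimate several times. Suppose
\eqref{eq:relation} holds with a complex number $z$ in place of $\theta$, where
$|z|\ge2K+1$. Let $L$ be the largest index with $c_L\ne0$. Then
\begin{equation}\label{eq:top}
L\ge1\quad\text{and}\quad|w|\ge\tfrac12|z|^L .
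\end{equation}
Indeed, the terms below $L$ have total modulus at most
$K|z|^L/(|z|-1)\le\frac12|z|^L$. So $|w|\ge\frac12|z|^L>0$. If $L$ were negative,
we would also have $|w|\le K/(|z|-1)<1$, which is impossible for a nonzero
integer.

\begin{theorem}\label{thm:salem}
Let $\theta>N$ be algebraic, and put $R=4N-2$. Suppose $\theta$ has conjugates
$z_1,z_2,z_3$, one of which may be $\theta$, with
\begin{equation}\label{eq:three}
|z_1|\ge R\max(1,|z_2|),\qquad|z_3|\le R^{-1}\min(1,|z_2|).
\end{equation}
Then $\mu_{\theta,N}$ has a Fourier frame. In particular, this holds for every
Salem number $\theta\ge4N-2$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:frame} it suffices to exclude a relation. Suppose there is
one, and let $L$ and $-L'$ be its largest and smallest indices. Note that
$R=2K+2$. Apply \eqref{eq:top} to $z_1$, and to $1/z_3$ with the indices
reflected. We get $L,L'\ge1$ and
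\[
|z_1|^L\le2|w|,\qquad|z_3|^{-L'}\le2|w| .
\]
The three conjugates are distinct, so $\theta$ has degree at least $3$. Hence
$L+L'\ge3$. Evaluating the relation at $z_2$ gives
\begin{align*}
|w|&\le KL\max(1,|z_2|)^L+KL'\min(1,|z_2|)^{-L'}\\
&\le2K\bigl(LR^{-L}+L'R^{-L'}\bigr)|w|
\le2K\Bigl(\frac1R+\frac2{R^2}\Bigr)|w|
=\frac{2K(2K+4)}{(2K+2)^2}\,|w| .
\end{align*}
This is impossible, since $w\neq0$. For a Salem number take $z_1=\theta$,
$z_3=1/\theta$ and $|z_2|=1$.
\end{proof}

\begin{corollary}\label{cor:almost}
Fix $N\ge2$ and $d\ge3$. Consider the integer polynomials
\[
x^d+b_{d-1}x^{d-1}+\dots+b_1x\pm1,\qquad|b_j|\le M .
\]
As $M\to\infty$, a proportion tending to $1$ of them have the property that
$\mu_{\theta,N}$ has a Fourier frame for every real root $\theta>N$. For $d=2$,
no root $\theta>N$ gives a Fourier frame.
\end{corollary}

\begin{proof}
By Hilbert's irreducibility theorem in the quantitative form of \cite{Coh81}, a
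proportion tending to $1$ are irreducible. Fix $\varepsilon>0$, and discard those
with $|b_1|<\varepsilon M$ or $|b_{d-1}|<\varepsilon M$. They form a proportion
$O(\varepsilon)$ when $M$ is large. Consider any sequence of the remaining
polynomials with $M\to\infty$.

The sum of the roots and the sum of their reciprocals give roots with
$|z_1|\ge\varepsilon M/d$ and $|z_3|\le d/(\varepsilon M)$. After division by
$M$, a subsequence converges to a polynomial of degree $d-1\ge2$ with a simple
zero at $0$. This limit has a nonzero root. By Hurwitz's theorem, along the
subsequence there are roots $z_2$ bounded away from $0$ and $\infty$. So
\eqref{eq:three} holds for all the remaining polynomials once $M$ is large. Now
let $\varepsilon\to0$. The last assertion is Theorem \ref{thm:pisot}(i).
\end{proof}

The next lemma follows from results of Boyd \cite{Boyd94} and Smyth \cite{Smy75}.
We give the short proof.

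\begin{lemma}\label{lem:circles}
If the conjugates of a real unit $\theta>1$ have only two distinct moduli, then
some power of $\theta$ is a quadratic unit or a complex cubic unit.
\end{lemma}

\begin{proof}
One modulus is $\theta$ and the other is less than $1$. Let $z$ be a conjugate
with $z\bar z=\theta^2$. For each automorphism $\sigma$ of the normal closure we
have $|\sigma z|\,|\sigma\bar z|=|\sigma\theta|^2$. Only two moduli are
available, so $|\sigma z|=|\sigma\theta|$. By Kronecker's theorem the unit
$z/\theta$ is a root of unity. Hence some power $\beta$ of $\theta$ is a Pisot
unit whose other conjugates all have the same modulus $\varrho$.

Suppose $\beta$ has degree at least $4$. Choose conjugates $z,z'$ of modulus
$\varrho$ with $z'\notin\{z,\bar z\}$. Apply to $z\bar z=z'\bar z'$ an
automorphism that sends $z$ to $\beta$. The left side then has modulus at least
$\beta\varrho$, and the right side has modulus $\varrho^2$. This is a
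contradiction. If $\beta$ is cubic with real conjugates, these are $\pm\varrho$,
and $\beta$ equals its own trace. That is also impossible.
\end{proof}

\begin{theorem}[Dichotomy for scaling numbers]\label{thm:dichotomy}
Let $\theta>1$ be a real number no power of which is a rational integer or a
complex cubic unit. Then exactly one of the following holds.

\noindent\textup{(i)} Some power of $\theta$ is a quadratic unit. In this case
$\mu_{\theta^k,N}$ has no Fourier frame for any $N\ge2$ and any $k$ with
$\theta^k>N$.

\noindent\textup{(ii)} For every $N\ge2$, the measure $\mu_{\theta^k,N}$ has a
Fourier frame for all sufficiently large $k$.
\end{theorem}

\begin{proof}
The assertion in (i) is Theorem \ref{thm:pisot}(i). Assume that no power of
$\theta$ is a quadratic unit, and fix $N$.

If $\theta$ is a unit, its conjugates have at least three distinct moduli, by
Lemma \ref{lem:circles}. Choose $z_1$ of largest modulus, $z_3$ of smallest
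modulus, and $z_2$ of intermediate modulus. Then $|z_1|>1>|z_3|$. For large $k$
their $k$th powers satisfy \eqref{eq:three}, and Theorem \ref{thm:salem} applies.

In the remaining cases we show that $\theta^k$ is $N$-free for large $k$, so that
Theorem \ref{thm:frame} applies. This is clear if $\theta$ is transcendental. Let
$\theta$ be algebraic, and suppose $w=\sum_{j\ne0}c_j\theta^{kj}$ is a relation
with $\theta^k\ge2K+1$. Its largest index $L$ is positive, by \eqref{eq:top}.

If $\theta$ is not an algebraic integer, there is a non-archimedean absolute
value with $|\theta|_v>1$. Put $\delta=\min_{1\le c\le K}|c|_v$. The top term has
absolute value at least $\delta|\theta|_v^{kL}$. All the other terms, and $w$,
have absolute value at most $|\theta|_v^{k(L-1)}$. This is impossible once
$\delta|\theta|_v^k>1$.

If $\theta$ is an algebraic integer but not a unit, there is a non-archimedean
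absolute value with $|\theta|_v<1$. For large $k$, the same argument applied to
the bottom term shows that no negative index occurs. The conjugates of $\theta$
do not all have modulus $\theta$, since otherwise $\theta^{\deg\theta}$ would be
an integer. So there are conjugates with $|z_1|>\max(1,|z_2|)$. For large $k$,
\eqref{eq:top} gives
\[
\tfrac12|z_1|^{kL}\le|w|\le KL\max(1,|z_2|)^{kL}.
\]
This is impossible for every $L\ge1$ once $(|z_1|/\max(1,|z_2|))^k>2K$.
\end{proof}

\section{Examples}\label{sec:ex}

\begin{example}
Let $N=2$. The largest root $6.705\ldots$ of $x^4-7x^3+3x^2-7x+1$ is a Salem
number, so its Cantor measure has a Fourier frame. The nearby quadratic unit
$\frac{7+3\sqrt5}{2}=6.854\ldots$ gives a Cantor measure with none.
\end{example}

\begin{example}
For a complex cubic unit $\theta>1$ we have $\varrho=\theta^{-1/2}$. So Theorem
\ref{thm:pisot}(ii) excludes Fourier frames whenever $s>2/3$. For $N=2$ this
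applies to the real root $2.205\ldots$ of $x^3-2x^2-1$.
\end{example}

\begin{example}
Both outcomes can occur for a single scaling number. Let $\theta$ be a totally
real cubic Pisot unit. Its other conjugates have moduli $\varrho$ and
$1/(\theta\varrho)$, where $\varrho\ge\theta^{-1/2}$. By Theorem \ref{thm:salem},
\[
\mu_{\theta,N}\text{ has a Fourier frame if }\ 4N-2\le\varrho^2\theta .
\]
On the other hand,
\[
\mu_{\theta,N}\text{ has no Fourier frame if }\ \varrho^{2/3}\theta<N<\theta .
\]
Indeed, in this range $s>2/3$. Hence $N\varrho^{-s}>\theta$, which is the
hypothesis of Theorem \ref{thm:pisot}(ii).

For the largest root of $x^3-2ax^2+ax-1$ we have $\varrho\to\frac12$ as the
integer $a$ tends to $\infty$. So for large $a$ there is a Fourier frame for all
$N\le\theta/17$, and there is none for $0.64\,\theta\le N<\theta$.
\end{example}

\begin{remark}\label{rem:open}
Being $N$-free is sufficient for a Fourier frame but not necessary, as
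$\mu_{4,2}$ shows. Our theorems do not decide the algebraic numbers that have a
relation and fall outside Theorem \ref{thm:pisot}. In particular, they do not
settle all Salem numbers between $N$ and $4N-2$. Complex cubic units are excluded
from Theorem \ref{thm:dichotomy} because their conjugates lie on only two
circles, so that comparing moduli cannot rule out a relation. We do not know
whether their high powers are $N$-free, or whether $2/3$ is the exact critical
dimension for them.
\end{remark}

\end{document}
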